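\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\K}{\mathbb{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tait}{\operatorname{Tait}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\brak}[1]{\left\langle #1\right\rangle}
\newcommand{\ov}[1]{\overline{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title{Anchored foams and Kronheimer--Mrowka instanton homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Kronheimer and Mrowka that the $SO(3)$ instanton invariant of a closed foam in $\RR^3$ equals its combinatorial evaluation. We also show that the combinatorial homology of planar webs is algorithmically computable.
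\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

As part of an approach to the four color theorem, Kronheimer and Mrowka \cite{KM} used $SO(3)$ gauge theory to assign an $\F$-vector space $J^\sharp(\Gamma)$ to each trivalent graph, or \emph{web}, in $\RR^3$. Singular cobordisms, called \emph{foams}, induce linear maps. In particular, a closed foam $F\subset\RR^4$ has an invariant $J^\sharp(F)\in\F$, which is a count of instantons. They also proposed combinatorial rules for a number $J^\flat(F)\in\F$ that ignores the embedding. They conjectured that these rules are consistent \cite[Conjecture 8.9]{KM}, and that
\begin{equation}\label{eq:conjecture}
J^\sharp(F)=J^\flat(F)\qquad\text{for every closed foam }F\subset\RR^3\subset\RR^4
\end{equation}
\cite[Conjecture 8.10]{KM}.

Khovanov and Robert \cite{KR} proved the first conjecture for foams in $\RR^3$. Adapting the Robert--Wagner formula \cite{RW}, they defined an evaluation $\brak F$ in the ring $R=\F[E_1,E_2,E_3]$ of symmetric polynomials, whose constant term is $J^\flat(F)$. The universal construction \cite{BHMV} then gives an $R$-module $\brak\Gamma$ and a vector space $J^\flat(\Gamma)$ for each planar web.

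Less has been established about the second conjecture. Xie \cite{Xie} identified $J^\sharp$ of closed oriented foams, which have no singular vertices, with Khovanov's $\mathfrak{sl}_3$ evaluation modulo $2$. Boozer \cite{Boozer2} showed that the functors $J^\sharp$ and $J^\flat$ differ on planar webs, which does not decide \eqref{eq:conjecture}. The conjecture implies that $J^\flat(\Gamma)$ is a subquotient of $J^\sharp(\Gamma)$, as explained in \cite[Section 2]{Boozer1}. That consequence is asserted in the introduction of \cite{KRconical}, but we know of no earlier proof of \eqref{eq:conjecture}. The difficulty is that the combinatorial rules cut facets along abstract curves, while the neck-cutting relation in gauge theory needs a disk in the complement of the foam. Even in $\RR^3$, the seams of a foam may be knotted, linked and twisted.

We work with the deformation of $J^\sharp$ over $\Lambda=\F[T_1^{\pm1},T_2^{\pm1},T_3^{\pm1}]$ constructed in \cite{KMdef}, which we denote by $\J$. In this theory a dot $u$ satisfies $u^3+Pu=0$, where
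\begin{equation}\label{eq:P}
P=T_1T_2T_3+T_1T_2^{-1}T_3^{-1}+T_1^{-1}T_2T_3^{-1}+T_1^{-1}T_2^{-1}T_3 .
\end{equation}
The roots of this cubic are $x_1=x_2=\sqrt P$ and $x_3=0$. Because two of them coincide, the individual terms of the Khovanov--Robert sum over colorings have poles, and the two theories cannot be compared one coloring at a time.

Our method resembles the \emph{anchored foams} of Akhmechet \cite{Akh} and Akhmechet--Khovanov \cite{AK}, whose terminology and labeling convention we adopt. There, the points where a foam meets a fixed line carry labels that prescribe the colors of facets. The state sum runs only over colorings that respect the labels, and the ground ring is enlarged to allow for the loss of symmetry. Our foams have labeled points but no line. Using only the labels $\{3\}$ and $\{1,2\}$, we get partial sums that have no pole at $x_1=x_2$ and that make sense in gauge theory. A foam anchored on every facet is a closed surface with extra sheets attached. We show that these sheets can be moved off any compressing disk of the surface, unless the evaluation vanishes. Since a closed surface in $S^3$ can be compressed to spheres, this evaluates every foam.

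Several ingredients have precedents. Algebraically the labels are idempotents, as in \cite{Lee,RoseWedrich}. On webs they give the edge decomposition of \cite{KMdef}, where the edges with $u=0$ are rerouted in order to compute ranks. The extra sheets behave like the double facets of $\mathfrak{gl}_2$ foams \cite{Blanchet,BHPW}. Computing a closed invariant in a deformation and then specializing is the strategy of \cite{Rasmussen,Tanaka}.

The outcome is the formula
\[
\J(F)=\brak F\big|_{E_1=E_3=0,\ E_2=P}=N(F)\,P^{\deg(F)/4},
\]
where $N(F)$ counts certain systems of disjoint spheres in $F$. Setting $T_i=1$ proves \eqref{eq:conjecture}. It also follows that, over the fraction field of $\Lambda$, the instanton functor on planar webs is isomorphic to the Khovanov--Robert functor. The argument uses the topology of $S^3$ and says nothing about foams that are knotted in $\RR^4$.

We settle a second question along the way. The spaces $J^\flat(\Gamma)$ and $\brak\Gamma$ are defined by infinitely many generators and relations. Boozer \cite[Section 2]{Boozer1}, who computed lower bounds for $\dim J^\flat(\Gamma)$, raised the question of whether this dimension can be computed by an algorithm; see also \cite[Section 2.5]{KRconical}. We prove that both spaces are computable.

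Section \ref{sec:background} recalls the two evaluations and lists the facts from gauge theory that we use. Anchored foams appear in Section \ref{sec:anchored}, and their local relations in Section \ref{sec:relations}. Section \ref{sec:closed} contains our main result, Theorem \ref{thm:main}. The functors are compared in Section \ref{sec:state spaces}, and the algorithm is given in Section \ref{sec:algorithm}.

\section{Webs and foams}\label{sec:background}

\subsection{Khovanov--Robert foam evaluation}

\begin{definition}
A \emph{web} is a finite trivalent graph $\Gamma\subset S^2$, possibly with loops, multiple edges and vertexless circles. Circles count as edges. A \emph{Tait coloring} colors the edges by $1,2,3$ so that all three colors appear at each vertex. Let $\Tait(\Gamma)$ be the number of Tait colorings.

A \emph{closed foam} is a compact PL $2$-complex $F\subset S^3$ in which the link of every point is a circle, a theta graph, or the $1$-skeleton of a tetrahedron. Points of the last two kinds form the \emph{seam graph} $s(F)$, and points of the last kind are its \emph{vertices}. The components of $F\setminus s(F)$ are the \emph{facets}, and they may carry dots. Foams in the $3$-ball with boundary a web are defined in the same way, and are products near the boundary. If $F$ and $G$ have the same boundary, $\ov GF$ is the closed foam obtained by gluing $F$ to the reflection of $G$.
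\end{definition}

We pass between $S^3$ and $\RR^3$, and between $S^2$ and $\RR^2$, by deleting a point. Let $d(F)$ and $v(F)$ be the numbers of dots and vertices of $F$. The \emph{degree}
\[
\deg F=2d(F)-2\chi(F)-\chi(s(F))
\]
is additive under gluing. For a closed foam, $\chi(s(F))=-v(F)$.

A \emph{coloring} $c$ of $F$ assigns a color in $\{1,2,3\}$ to each facet so that all three colors appear along each seam. The closure $F_{ij}(c)$ of the facets colored $i$ or $j$ is an orientable surface. For closed $F$, set
\begin{equation}\label{eq:state sum}
\brak{F,c}=\frac{\prod_f x_{c(f)}^{d(f)}}{\prod_{i<j}(x_i+x_j)^{\chi(F_{ij}(c))/2}},\qquad \brak F=\sum_c\brak{F,c},
\end{equation}
where $d(f)$ is the number of dots on the facet $f$. Let $R=\F[E_1,E_2,E_3]$, where the $E_i$ are the elementary symmetric polynomials in $x_1,x_2,x_3$, and let $\deg x_i=2$.

\begin{theorem}[{\cite[Theorem 2.17]{KR}}]\label{thm:KR}
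The evaluation $\brak F$ lies in $R$ and is homogeneous of degree $\deg F$.
\end{theorem}

Given a ring homomorphism $\varphi:R\to R'$, the \emph{state space} $\brak\Gamma_\varphi$ is the free $R'$-module on foams with boundary $\Gamma$, modulo the kernel of the form $(F,G)\mapsto\varphi\brak{\ov GF}$. The identity of $R$ gives $\brak\Gamma$. The map $R\to\F$ that kills the $E_i$ gives $J^\flat(F)$ and $J^\flat(\Gamma)$. The following observation is implicit in \cite{KR}.

\begin{lemma}\label{lem:rank}
If $R'$ is a field, the form $\varphi\brak{\ov GF}$ has rank at most $\Tait(\Gamma)$.
\end{lemma}

\begin{proof}
After adjoining square roots of the $x_i+x_j$, formula \eqref{eq:state sum} defines $\brak{F,c}$ for foams with boundary. For a Tait coloring $\tau$, let $F(\tau)$ be the sum of $\brak{F,c}$ over the colorings that extend $\tau$. Bicolored surfaces are glued along circles, so $\brak{\ov GF}=\sum_\tau G(\tau)F(\tau)$. Hence all minors of size $\Tait(\Gamma)+1$ vanish in $R$, and so also in $R'$.
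\end{proof}

Let $S$, $\Theta$ and $\Xi$ be the suspensions in $S^3$ of the circle, the theta web and the tetrahedral web. Without dots they have degrees $-4$, $-6$ and $-6$.

\subsection{Kronheimer--Mrowka instanton homology}

The functor $J^\sharp$ is defined on webs in $\RR^3$ and isotopy classes of dotted foams in $\RR^3\times[0,1]$ \cite{KM}. Its deformation $\J$ by local coefficients \cite{KMdef} is a functor from the same category to $\Lambda$-modules. Each instanton is counted with a weight that is a monomial in the $T_i$, and a flat connection has weight $1$.

\begin{theorem}[\cite{KMdef}]\label{thm:KM}
Let $P\in\Lambda$ be as in \eqref{eq:P}.
\begin{enumerate}
\item We have $\J(\varnothing)=\Lambda$. For a closed foam $F$, setting $T_1=T_2=T_3=1$ in $\J(F)\in\Lambda$ gives $J^\sharp(F)$.
\item The dot operator $u$ of an edge satisfies $u^3+Pu=0$. The three dot operators at a vertex satisfy
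\begin{equation}\label{eq:dots}
u_1+u_2+u_3=0,\qquad u_1u_2+u_1u_3+u_2u_3=P,\qquad u_1u_2u_3=0.
\end{equation}
\item If $\Gamma$ is planar, then $\J(\Gamma)$ has rank $\Tait(\Gamma)$ over $\Lambda$.
\end{enumerate}
\end{theorem}

Our only other input from gauge theory concerns the three foams above.

\begin{lemma}\label{lem:basic values}
Let $F$ be $S$, $\Theta$ or $\Xi$ with some dots. If $\deg F<0$, then $\J(F)=0$. If $F$ is $S$ with two dots, or is $\Theta$ or $\Xi$ with $0$, $1$ and $2$ dots on the three facets along a seam, then $\J(F)=1$.
\end{lemma}

\begin{proof}
For $S$ and $\Theta$ this is computed in \cite{KMdef}, and the same argument covers $\Xi$. By the dimension formula of \cite[Section 2]{KM}, the moduli space of action $\kappa$, cut down by the dots, has dimension
\[
8\kappa+\chi(F)-\tfrac12v(F)-d(F)=8\kappa-\tfrac12\deg F.
\]
Here $\kappa\geq0$, with equality only for flat connections. If $\deg F<0$, there is no zero-dimensional moduli space to count. If $\deg F=0$, only flat connections are counted, so $\J(F)=J^\sharp(F)$. In the listed cases $J^\sharp(F)=1$ by \cite[Section 5]{KM}.
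\end{proof}

\section{Anchored foams and instanton homology}

In this section $\K$ is a field of characteristic $2$ and $P\in\K$ is nonzero. Let $\varphi_P:R\to\K$ send $(E_1,E_2,E_3)$ to $(0,P,0)$. The \emph{instanton case} is the one where $\K$ is the fraction field of $\Lambda$ and $P$ is given by \eqref{eq:P}.

\subsection{Anchored foams and their evaluations}\label{sec:anchored}

We first isolate what the two theories have in common. A polynomial in $u$ placed on a facet stands for the corresponding linear combination of dotted foams.

\begin{definition}
A \emph{foam invariant} is a function $Z$ from isotopy classes of closed dotted foams in $S^3$ to $\K$ with the following properties.
\begin{itemize}
\item[(Z1)] $Z(\varnothing)=1$, and for each web $\Gamma$ the form $Z(\ov GF)$ on foams with boundary $\Gamma$ has rank at most $\Tait(\Gamma)$.
\item[(Z2)] Dots satisfy $u^3+Pu=0$ on each facet, and \eqref{eq:dots} along each seam.
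\item[(Z3)] $Z$ takes the values listed in Lemma \ref{lem:basic values}.
\end{itemize}
\end{definition}

Property (Z1) for the empty web says that $Z(F\sqcup G)=Z(F)Z(G)$ whenever a sphere separates $F$ from $G$.

\begin{proposition}\label{prop:two invariants}
The function $\varphi_P\brak{-}$ is a foam invariant. In the instanton case, so is $\J$.
\end{proposition}

\begin{proof}
For $\varphi_P\brak-$, property (Z1) is Lemma \ref{lem:rank}, and (Z2) is the image under $\varphi_P$ of identities that hold term by term in \eqref{eq:state sum}. Foams of negative degree evaluate to zero by Theorem \ref{thm:KR}. The sphere with two dots evaluates to $\sum_i x_i^2/\prod_{j\ne i}(x_i+x_j)=1$. Each of $\Theta$ and $\Xi$ has six colorings, with all bicolored surfaces spheres, so the remaining values follow from the Vandermonde identity.

For $\J$, regard $S^3$ as the unit sphere in $\RR^4$. Isotopies of $S^3$ extend to $\RR^4$, so $\J(F)$ is an isotopy invariant of $F\subset S^3$. A ball in $S^3$ containing $F$ can be flattened by an isotopy of $\RR^4$, so this is also the invariant of $F\subset\RR^3\subset\RR^4$. The form $\J(\ov GF)$ factors through $\J(\Gamma)\otimes\K$. Now (Z1)--(Z3) follow from Theorem \ref{thm:KM} and Lemma \ref{lem:basic values}.
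\end{proof}

\begin{definition}
An \emph{anchored foam} is a foam with finitely many \emph{anchor points} in the interiors of its facets. Each anchor point $p$ has a label $\ell(p)\subset\{1,2,3\}$. The evaluation of a closed anchored foam is the sum of $\brak{F,c}$ over the colorings $c$ such that, for every $p$, the facet containing $p$ has its color in $\ell(p)$.
\end{definition}

Unless we say otherwise, every label is $\{3\}$ or $\{1,2\}$. The polynomial
\[
e(u)=\frac{(u+x_1)(u+x_2)}{(x_3+x_1)(x_3+x_2)}
\]
equals $1$ at $x_3$ and $0$ at $x_1$ and $x_2$. An anchor point labeled $\{3\}$ can therefore be replaced by $e(u)$, and one labeled $\{1,2\}$ by $1+e(u)$. By Theorem \ref{thm:KR}, the anchored evaluation has no denominator $x_1+x_2$. We may thus set $x_1=x_2=\sqrt P$ and $x_3=0$, and the two kinds of anchor point become
\begin{equation}\label{eq:idempotents}
e_3=1+P^{-1}u^2,\qquad e_{12}=P^{-1}u^2 .
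\end{equation}

From now on we fix an arbitrary foam invariant $Z$, and extend it to anchored foams by \eqref{eq:idempotents}. By (Z2), $e_3$ and $e_{12}$ are orthogonal idempotents with sum $1$. Call a facet \emph{phantom} if it is labeled $\{3\}$, and \emph{solid} if it is labeled $\{1,2\}$. On a phantom facet $u=0$. On a solid facet $u^2=P$, so $u$ is invertible there.

\begin{definition}
A foam is \emph{fully anchored} if every facet is either phantom or solid, and exactly one of the three sheets along each seam is phantom. Its \emph{body} $\Sigma$ is the closure of the union of the solid facets.
\end{definition}

At a vertex of a fully anchored foam, the phantom corners form a perfect matching in the tetrahedral link. The four solid corners then form a disk, and the two phantom corners lie on opposite sides of it. So the body of a closed foam is a closed surface in $S^3$, and in a bicollar $\Sigma\times[-1,1]$ the foam is
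\begin{equation}\label{eq:collar}
(\Sigma\times\{0\})\cup(C_+\times[0,1])\cup(C_-\times[-1,0]).
\end{equation}
Here $C_+$ and $C_-$ are closed $1$-manifolds in $\Sigma$ that cross transversely at the vertices. We call their components \emph{seam curves}.

\begin{lemma}\label{lem:expansion}
For a closed foam $F$, the value $Z(F)$ is the sum of the values of its full anchorings. In a fully anchored foam, dots may be moved freely within a component of the body.
\end{lemma}

\begin{proof}
Insert $1=e_3+e_{12}$ on each facet and expand. A term with three solid sheets along a seam vanishes, since $u_1u_2u_3$ is both zero and invertible. A term with two or more phantom sheets along a seam vanishes, since $u_1u_2+u_1u_3+u_2u_3$ is both zero and $P$. If the third sheet is phantom, then $u_1+u_2+u_3=0$ gives $u_1=u_2$.
\end{proof}

Define a linear map $\eps:\K[u]/(u^2+P)\to\K$ by $\eps(1)=P^{-1}$ and $\eps(u)=0$.

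\begin{lemma}\label{lem:anchored values}
A phantom sphere has value $P^{-1}$. A solid sphere carrying the polynomial $b$ has value $\eps(b)$. Any full anchoring of $\Theta$ or $\Xi$, with $b$ on its body, has value $\eps(u^{-1}b)$.
\end{lemma}

\begin{proof}
It suffices to take $b=1$ and $b=u$. The sphere with $0,1,2,3$ dots has value $0,0,1,0$, which gives the first two claims. A full anchoring of $\Theta$ or $\Xi$ is determined by one of its phantom facets. By the proof of Lemma \ref{lem:expansion}, its value is obtained by placing $e_3$ on that facet and $b$ on an adjacent one. By (Z3) the result is $0$ for $b=1$ and $P^{-1}$ for $b=u$.
\end{proof}

\subsection{Local relations}\label{sec:relations}

An equality between foams will mean that $Z$ takes the same value on both sides, after any common closure if there is boundary.

\begin{lemma}\label{lem:test}
Let $t=\Tait(\Gamma)$, and let $G_1,\dots,G_t$ be anchored foams with boundary $\Gamma$ whose Gram matrix $(Z(\ov{G_i}G_j))$ is invertible. If a linear combination $X$ of foams with boundary $\Gamma$ satisfies $Z(\ov{G_i}X)=0$ for all $i$, then $X=0$.
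\end{lemma}

\begin{proof}
The functionals $Z(\ov{G_i}\,\cdot\,)$ are linearly independent. By (Z1), every functional $Z(\ov G\,\cdot\,)$ lies in their span.
\end{proof}

Let $D$ be an embedded disk such that $D\cap F=\partial D$ lies in the interior of a facet. To \emph{compress} $F$ along $D$ is to replace an annular neighborhood of $\partial D$ by two parallel copies of $D$. These inherit the label of the facet.

\begin{lemma}\label{lem:neck}
Let $F'$ be obtained by compressing a fully anchored foam $F$, and let $u'$ and $u''$ denote dots on the two new disks. Then
\[
F=PF'\quad\text{if the facet is phantom},\qquad F=(P+u'u'')F'\quad\text{if it is solid}.
\]
\end{lemma}

\begin{proof}
The boundary of a neighborhood of $D$ meets $F$ in two circles, a web with nine Tait colorings. Fill each circle by a phantom disk, a solid disk, or a solid disk with one dot. The Gram matrix of these nine foams is the tensor square of $\operatorname{diag}(P^{-1},P^{-1},1)$, so Lemma \ref{lem:test} applies. It reduces the two relations to the identities $P^{-1}=P\cdot P^{-2}$ and
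\[
\eps(bb')=P\eps(b)\eps(b')+\eps(ub)\eps(ub'),\qquad b,b'\in\{1,u\},
\]
which hold by the definition of $\eps$.
\end{proof}

A \emph{bubble} is a phantom disk that, together with a solid disk, bounds a ball whose interior is disjoint from the foam.

\begin{lemma}\label{lem:bubble}
If $F'$ is obtained from $F$ by erasing a bubble, then $F=u^{-1}F'$, where $u$ is a dot on the adjacent component of the body.
\end{lemma}

\begin{proof}
Compress the body along a curve surrounding the bubble. This splits off a copy of $\Theta$. By Lemmas \ref{lem:neck} and \ref{lem:anchored values},
\[
F=P\eps(u^{-1})F'+\eps(1)\,uF'=P^{-1}uF'. \qedhere
\]
\end{proof}

Now take an arc in the body that joins two seam points and otherwise avoids the seams. By \eqref{eq:collar}, it has a neighborhood $[-1,1]^3$ in which the foam is the following foam $G$. The body is the square $z=0$, the arc lies on the $x$-axis, and there are two vertical phantom sheets attached along $x=\pm\frac12$. We define two moves, shown in Figure \ref{fig:moves}.
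\begin{itemize}
\item Suppose the two sheets are on the same side of the body. The \emph{band move} replaces the two seams by two arcs that pair the same four endpoints the other way and avoid the $x$-axis. The two sheets are replaced by one phantom disk on that side, bounded by the new seams and the two phantom edges of $\partial G$.
\item Suppose they are on opposite sides. The \emph{finger move} pushes one sheet horizontally until its seam crosses the other seam twice, once on each side of the $x$-axis.
\end{itemize}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1]
\foreach \s in {0,3.2,7.6,10.8}{
  \draw[gray] (\s-1,-1) rectangle (\s+1,1);
  \draw[dotted] (\s-1,0) -- (\s+1,0);}
\draw[very thick] (-.5,-1) -- (-.5,1);
\draw[very thick] (.5,-1) -- (.5,1);
\draw[->] (1.25,0) -- (1.95,0);
\draw[very thick] (2.7,1) .. controls (2.7,.1) and (3.7,.1) .. (3.7,1);
\draw[very thick] (2.7,-1) .. controls (2.7,-.1) and (3.7,-.1) .. (3.7,-1);
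\draw[very thick] (7.1,-1) -- (7.1,1);
\draw[very thick,dashed] (8.1,-1) -- (8.1,1);
\draw[->] (8.85,0) -- (9.55,0);
\draw[very thick] (10.3,-1) -- (10.3,1);
\draw[very thick,dashed] (11.3,-1) .. controls (9.55,-.4) and (9.55,.4) .. (11.3,1);
\end{tikzpicture}
\caption{The band move (left) and the finger move (right), drawn on the body. Unbroken and dashed seams have their phantom sheets on opposite sides. The dotted line is the $x$-axis.}\label{fig:moves}
\end{figure}

\begin{lemma}\label{lem:band finger}
If $G'$ is obtained from $G$ by a band move or a finger move, then $G'=uG$, where $u$ is a dot on the body. Equivalently, $G=P^{-1}uG'$.
\end{lemma}

\begin{proof}
The web $\partial G$ consists of two digons joined in a cycle, and has $12$ Tait colorings. The foam underlying $G$ has a central facet and two further facets at each of its two seams. It has five full anchorings. These are mutually orthogonal, because any two of them differ on an edge of $\partial G$.

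In four of them the central facet is solid and the body is a disk. The double is then a solid sphere with two bubbles. By Lemma \ref{lem:bubble}, decorations $b,b'\in\{1,u\}$ pair to $\eps(u^{-2}bb')$, a nondegenerate form of rank $2$. In the fifth, the central facet is phantom and the body consists of two disks. Compressing the central annulus of the double leaves two copies of $\Theta$. The form is $P\,\eps(u^{-1}b_1b_1')\,\eps(u^{-1}b_2b_2')$, which is nondegenerate of rank $4$. We have found $12$ foams to which Lemma \ref{lem:test} applies.

Of these, only $G$ and $uG$ have the same boundary labels as $G'$. The closed foam $\ov GG'$ is $\Theta$ for the band move. For the finger move it is a sphere with a disk attached on each side, along circles that cross twice, and this is $\Xi$. In both cases
\[
Z(\ov{bG}\,G')=\eps(u^{-1}b)=\eps(u^{-2}\,b\,u)=Z(\ov{bG}\,uG).\qedhere
\]
\end{proof}

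\subsection{Instanton invariants of closed foams}\label{sec:closed}

We use the following standard fact.

\begin{lemma}\label{lem:compressible}
If a closed surface $Y\subset S^3$ is not a union of spheres, there is an embedded disk $D$ with $D\cap Y=\partial D$ and $\partial D$ essential in $Y$.
\end{lemma}

\begin{proof}
By the loop theorem, some essential curve in $Y$ bounds an embedded disk $D$ whose interior is transverse to $Y$. Choose the curve and the disk so that the interior of $D$ meets $Y$ in as few circles as possible, and suppose that there is such a circle. If one of them bounds a disk in $Y$, surgery of $D$ along an innermost such disk lowers their number. Otherwise an innermost subdisk of $D$ has essential boundary and fewer circles.
\end{proof}

\begin{proposition}\label{prop:genus}
Let $F$ be a closed fully anchored foam. If some component of its body has positive genus, then $Z(F)=0$.
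\end{proposition}

\begin{proof}
We use induction on the sum of the squares of the genera of the components of the body $\Sigma$. Let $D$ be a disk given by Lemma \ref{lem:compressible} for $Y=\Sigma$. We may assume that $\gamma=\partial D$ avoids the vertices and is transverse to the seams. Call a point of $\gamma\cap s(F)$ \emph{inner} if its phantom sheet leaves $\Sigma$ on the same side as $D$, and \emph{outer} otherwise.

Band moves, finger moves and compressions of phantom facets do not change $\Sigma$. By Lemmas \ref{lem:neck} and \ref{lem:band finger}, each expresses $F$ as a multiple of the new foam, possibly with one more dot. So we are free to perform them.

A finger move along an arc of $\gamma$ exchanges adjacent inner and outer points. Using these, make the inner points consecutive on $\gamma$. A band move along an arc of $\gamma$ removes two adjacent points of the same kind. Using these, leave at most one point of each kind. Now make the interior of $D$ transverse to the phantom facets. They meet $D$ in a compact $1$-manifold whose boundary is the set of inner points. Hence there are no inner points, and the intersection is a union of circles. Remove these circles, innermost first, by compressing phantom facets along subdisks of $D$. We now have $D\cap F=\gamma$.

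Suppose one outer point remains. The boundary of a regular neighborhood of $D$ meets $F$ in two loops joined by an edge. This web has no Tait coloring, so $Z(F)=0$ by (Z1).

Otherwise $\gamma$ lies in a solid facet, and compressing along $D$ gives $F=(P+u'u'')F'$. If $\gamma$ does not separate its component of $\Sigma$, the new disks lie in one component of the body of $F'$. Then $u'u''=P$ by Lemma \ref{lem:expansion}, and $Z(F)=0$. If $\gamma$ separates, it divides its component into two pieces of positive genus. The sum of the squares of the genera drops, and both terms vanish by induction.
\end{proof}

\begin{definition}
Let $F$ be a closed fully anchored foam whose body is a union of spheres $\Sigma_1,\dots,\Sigma_n$, with $n\geq0$. Let $d_r$, $v_r$ and $c_r$ be the numbers of dots, vertices and seam curves on $\Sigma_r$. The number $v_r$ is even, since it counts intersections of closed curves on a sphere. We say that $F$ is \emph{even} if all dots lie on the body and
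\[
w_r=d_r+\tfrac12v_r+c_r
\]
is even for every $r$. A fully anchored foam whose body is not a union of spheres is not even.
\end{definition}

\begin{proposition}\label{prop:spheres}
Let $F$ be a closed fully anchored foam. If $F$ is even, then $4$ divides $\deg F$ and $Z(F)=P^{\deg(F)/4}$. Otherwise $Z(F)=0$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:genus}, and since $u=0$ on phantom facets, we may assume that the body is a union of spheres and carries all the dots. Consider the following operations $F\mapsto F_1$, whose effects on $Z$ are given by Lemmas \ref{lem:neck}--\ref{lem:band finger}.
\[
\begin{array}{l|l|l}
\text{operation}&\text{relation}&\text{degree}\\ \hline
\text{compress a phantom facet}&F=PF_1&\deg F=\deg F_1+4\\
\text{replace a bubble by a dot}&F=P^{-1}F_1&\deg F=\deg F_1-4\\
\text{undo a finger move and add a dot}&F=F_1&\deg F=\deg F_1
\end{array}
\]
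None of them changes the numbers $w_r$. So the proposition holds for $F$ if it holds for $F_1$.

Suppose some sphere $\Sigma_r$ contains seams. Choose a connected component $C$ of $s(F)\cap\Sigma_r$ such that all the other components lie in a single face of $C$.

If $C$ is a circle, it bounds a disk in $\Sigma_r$ with no seams inside. Push this disk into the collar \eqref{eq:collar} and compress the phantom facet along it. This creates a bubble bounded by $C$, which we replace by a dot.

Otherwise $C$ is a connected $4$-valent graph. The sides of each face alternate between $C_+$ and $C_-$, so each face has an even number $k$ of sides. Euler's formula gives $\sum(4-k)=8$, summed over the faces. Hence there are at least four bigons, and one of them contains no other seams. Its two corners are distinct, since two seam curves on a sphere cannot cross exactly once. We can therefore undo a finger move there.

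In either case the total number of vertices and seam curves drops, so we may assume that $F$ has no seams. Then $F$ is a closed surface, and its components of positive genus are phantom. By Lemma \ref{lem:compressible}, finitely many compressions turn it into a union of spheres. Both $Z$ and $P^{\deg/4}$ are multiplicative over such unions, and the case of one sphere is Lemma \ref{lem:anchored values}.
\end{proof}

For a closed foam $F$, let $N(F)$ be the number of its full anchorings that are even. It is zero unless $4$ divides $\deg F$, and we then read $N(F)P^{\deg(F)/4}$ as zero.

\begin{theorem}\label{thm:main}
For each $\K$ and $P$ there is exactly one foam invariant, and it is given by $Z(F)=N(F)P^{\deg(F)/4}$. For every closed dotted foam $F\subset\RR^3\subset\RR^4$,
\begin{equation}\label{eq:main}
\J(F)=\brak F\big|_{E_1=E_3=0,\ E_2=P}\quad\text{in }\Lambda,
\end{equation}
and
\[
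J^\sharp(F)=J^\flat(F)=\begin{cases}N(F)\bmod 2&\text{if }\deg F=0,\\ 0&\text{otherwise.}\end{cases}
\]
\end{theorem}

\begin{proof}
The formula for $Z$ follows from Lemma \ref{lem:expansion} and Proposition \ref{prop:spheres}. Proposition \ref{prop:two invariants} gives existence, and shows that the formula applies to both sides of \eqref{eq:main}. They therefore agree in the fraction field of $\Lambda$, and hence in $\Lambda$. Now set $T_1=T_2=T_3=1$, which sends $P$ to $0$. The left side becomes $J^\sharp(F)$ by Theorem \ref{thm:KM}, and the right side becomes the constant term $J^\flat(F)$ of $\brak F$. The last equality holds because $\brak F$ is homogeneous of degree $\deg F$.
\end{proof}

\begin{example}
Let $F$ be a connected surface of genus $g\geq1$ without dots, embedded in any way in $\RR^3$. Only the phantom anchoring is even, so $\J(F)=P^{g-1}$. Next let $F$ be the boundary of a possibly knotted solid torus, together with two meridian disks, and put two dots on one of its two annuli. In the only even anchoring, the body consists of the dotted annulus and the two disks. Since $\deg F=0$, we get $J^\sharp(F)=1$.
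\end{example}

\subsection{State spaces of planar webs}\label{sec:state spaces}

Following \cite{KMdef}, a \emph{$1$-set} of a web $\Gamma$ is a set $\sigma$ of edges that contains exactly one half-edge at each vertex. The other edges form $n(\sigma)$ disjoint cycles. The $1$-set is \emph{even} if each of these cycles has an even number of vertices. Grouping Tait colorings by their set of edges of color $3$ gives
\begin{equation}\label{eq:tait}
\Tait(\Gamma)=\sum_{\sigma\text{ even}}2^{n(\sigma)}.
\end{equation}

\begin{lemma}\label{lem:basis}
For each even $1$-set $\sigma$ there is a fully anchored foam $G_\sigma$ with boundary $\Gamma$, whose phantom boundary edges are those of $\sigma$ and whose body consists of $n(\sigma)$ disks. Placing at most one dot on each of these disks, and letting $\sigma$ vary, gives $\Tait(\Gamma)$ anchored foams whose Gram matrix for $Z$ is invertible.
\end{lemma}

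\begin{proof}
Span the cycles by disjoint disks, which cut the $3$-ball into smaller balls. Consider one side of one cycle in $S^2$. The vertices of $\Gamma$ strictly on that side lie on even cycles, so their number is even. Counting ends of edges of $\sigma$ shows that an even number of them reach the cycle from that side. Join these ends in pairs by disjoint chords of the spanning disk, keeping the chords for the two sides transverse. On the boundary of each small ball, the chords for that side and the edges of $\sigma$ form disjoint simple closed curves. Span these curves by disjoint phantom disks. The result is $G_\sigma$.

The count is \eqref{eq:tait}. Foams with different $\sigma$ are orthogonal, because their labels conflict. The body of $\ov{G_\sigma}G_\sigma$ consists of $n(\sigma)$ spheres. By Proposition \ref{prop:spheres}, two distributions of dots in $\{0,1\}^{n(\sigma)}$ pair nontrivially exactly when their sum is a certain fixed vector modulo $2$. So the Gram matrix has exactly one nonzero entry in each row and each column.
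\end{proof}

\begin{theorem}\label{thm:functors}
In the instanton case, there is an isomorphism
\[
\brak\Gamma_{\varphi_P}\cong\J(\Gamma)\otimes_\Lambda\K
\]
for every planar web $\Gamma$, and the foams of Lemma \ref{lem:basis} form a basis of both sides. Moreover, $J^\flat(\Gamma)$ is a subquotient of $J^\sharp(\Gamma)$. Both identifications are natural for foams in $\RR^2\times[0,1]$.
\end{theorem}

\begin{proof}
Send a foam with boundary $\Gamma$ to the element of $\J(\Gamma)\otimes\K$ that it defines. This space has dimension $\Tait(\Gamma)$. Hence the foams of Lemma \ref{lem:basis} give a basis of it, and their reflections give a basis of its dual. So the map is onto, and its kernel is the kernel of the form $\J(\ov GF)$. By Theorem \ref{thm:main}, this form is $\varphi_P\brak{\ov GF}$.

Similarly, let $U\subset J^\sharp(\Gamma)$ be spanned by the foams in $\RR^2\times[0,1]$ from $\varnothing$ to $\Gamma$. Let $U_0\subset U$ be the subspace killed by all of their reflections. Theorem \ref{thm:main} gives $U/U_0=J^\flat(\Gamma)$. In each case cobordisms act on generators by gluing, which proves naturality.
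\end{proof}

\subsection{Computing state spaces}\label{sec:algorithm}

We return to the ground ring $R$, and equalities of foams now hold in $\brak\Gamma$. The class of a foam depends only on the abstract dotted complex together with the inclusion of $\Gamma$, and it is zero if the foam has no coloring.

We will use the following consequence of the circle, digon and square decompositions in \cite[Section 3.3]{KR}. The state space of a bipartite web is generated by foams without vertices, and that of a union of circles is generated by unions of dotted disks.

A \emph{seam circle} is a component of $s(F)$ that is a circle. Let $\mathcal A(F)$ be the graph with a node for each seam circle, and an edge for each annular facet both of whose boundary components are seam circles.

\begin{definition}
A foam $F$ with boundary $\Gamma$ is \emph{reduced} if it has a coloring, it has no closed components, every facet that is a disk meets $\Gamma$, and $\mathcal A(F)$ is a forest.
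\end{definition}

\begin{lemma}\label{lem:reduced}
Reduced foams generate $\brak\Gamma$.
\end{lemma}

\begin{proof}
Order foams first by the number of vertices and then by the number of seam circles. Let $F$ have a coloring. We show that $F$ is a combination of smaller foams if it has a disk facet disjoint from $\Gamma$, or if $\mathcal A(F)$ has a cycle. This suffices, because a closed component can be replaced by its evaluation.

Let $f$ be a disk facet disjoint from $\Gamma$, and choose a coloring $c$ with $c(f)=3$. Each component of $F_{12}(c)$ separates the ball, so $f$ lies on one side of the component containing $\partial f$. The two corners of color $3$ at a vertex lie on opposite sides of this surface. Hence $\partial f$ passes through each vertex at most once, and the closure of $f$ is an embedded disk. Let $k$ be the number of vertices on $\partial f$. It is even, because the colors $1$ and $2$ alternate along a parallel curve in $F_{12}(c)$.

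The boundary of a regular neighborhood of this disk meets $F$ in the $1$-skeleton of a $k$-gonal prism, which is bipartite. If $k>0$, rewrite the part of $F$ in this ball in terms of foams without vertices. If $k=0$, the web consists of two circles, and rewriting in terms of dotted disks removes a seam circle.

Next let $f$ be an edge of $\mathcal A(F)$. Since $F$ has a coloring, $f$ joins two distinct seam circles. In a solid torus around $f$, the foam is $S^1$ times a planar trivalent tree with four ends. Move all dots out of the solid torus, using $u_1+u_2+u_3=E_1$ for those on $f$. Let $F^*$ be obtained by substituting the other planar tree, and let $F_0$ and $F_1$ be obtained by substituting the two pairs of disjoint arcs. We claim that
\begin{equation}\label{eq:flip}
F+F^*+F_0+F_1=0.
\end{equation}
Indeed, bicolored surfaces meet the solid torus in annuli. So in any closure, a term of \eqref{eq:state sum} depends only on the coloring outside the solid torus. A coloring of the four ends with cyclic pattern $iiii$ extends to both pairs of arcs. One with pattern $iijj$ extends to one pair of arcs and one tree, and one with pattern $ijij$ extends to both trees. There are no other extensions, so the terms cancel in pairs. The foams $F_0$ and $F_1$ are smaller than $F$, so we may replace $F$ by $F^*$. If $F^*$ has no coloring, we are done.

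Now take an embedded cycle of length $l\geq2$ in $\mathcal A(F)$. Its annuli form an embedded torus, and at each of its $l$ seam circles the third sheet leaves on one side of this torus. Apply \eqref{eq:flip} to an annulus of the cycle. If the third sheets at its two ends are on the same side, the cycle becomes shorter. If they are on opposite sides, they change places along the cycle. When $l\geq3$, two of the sheets are on the same side, so we can make them adjacent and shorten the cycle. We may therefore assume that $l=2$.

In that case the two third sheets have the same color $k$ in every coloring, and the two annuli take the other colors $i$ and $j$ in either order. If they carry $a$ and $b$ dots, the two orders together contribute $x_i^ax_j^b+x_j^ax_i^b$. This equals $q(x_k)$ for a polynomial $q\in R[u]$ that does not depend on $k$. Erase one annulus, and replace the dots on the other by $q(u)$. This preserves the evaluation of every closure and removes two seam circles.
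\end{proof}

The next step uses a theorem of Matou\v sek, Sedgwick, Tancer and Wagner \cite{MSTW}: there is an algorithm that decides whether a finite $2$-dimensional simplicial complex has a PL embedding in $\RR^3$.

\begin{lemma}\label{lem:list}
Let $\Gamma$ have $e$ edges. Every reduced foam with boundary $\Gamma$ has degree at least $-2e$. For each integer $\delta$, the reduced foams of degree at most $\delta$ form finitely many abstract types, and an algorithm lists these types given $\Gamma$ and $\delta$.
\end{lemma}

\begin{proof}
Let $\Gamma$ have $2m$ vertices. Then $\chi(s(F))=m-v(F)$ and $\chi(s(F)\cup\Gamma)=-2m-v(F)$, so
\[
\deg F=2d(F)+3v(F)+3m-2\sum_f\chi(f).
\]
In a reduced foam, every facet is orientable and has nonempty boundary, and at most $e$ facets are disks. This gives the lower bound.

Suppose that $\deg F\leq\delta$, and let \emph{bounded} mean bounded by a computable function of $e$ and $\delta$. The formula bounds $d(F)$, $v(F)$, and the sum of $|\chi(f)|$ over all facets. Hence the facets other than annuli are bounded in number and in topological type. The graph obtained from $s(F)\cup\Gamma$ by deleting the seam circles has a bounded number of edges, and each edge meets at most three sheets. This bounds the number of annuli that are not edges of $\mathcal A(F)$.

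If $\mathcal A(F)$ has $n$ nodes, it has at most $n$ edges, since it is a forest. So at least $n$ of the $3n$ sheets along seam circles belong to facets that we have already bounded. Thus $n$ is bounded too. An abstract foam is determined by the graph $s(F)\cup\Gamma$, the types of the facets, their attaching paths and their dots. We can therefore write down a finite list of abstract complexes $X\supset\Gamma$ that contains all reduced foams of degree at most $\delta$. The local models, the degree and the conditions for being reduced can be checked combinatorially.

It remains to decide whether $X$ embeds in the ball with boundary $\Gamma$. Choose a simple closed curve $\omega\subset S^2$ that is transverse to $\Gamma$ and meets each of its components. Form the complex
\[
X^+=X\cup_\Gamma S^2\cup_\omega D^2 .
\]
If $X$ embeds as required, then $X^+$ embeds in $S^3$. Conversely, suppose that $X^+\subset S^3$. The sphere $S^2$ bounds two balls, and $D^2$ divides one of them in two. The open collar in $X$ of a component of $\Gamma$ is connected and approaches $S^2$ on both sides of $\omega$. It must therefore lie in the other ball. Since $X$ has no closed components, all of $X$ lies in that ball. So \cite{MSTW}, applied to $X^+$, decides the question.
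\end{proof}

\begin{theorem}\label{thm:algorithm}
There is an algorithm that, given a planar web $\Gamma$, computes the graded dimension of $J^\flat(\Gamma)$ and a finite presentation of the graded $R$-module $\brak\Gamma$.
\end{theorem}

\begin{proof}
The form defining $J^\flat(\Gamma)$ pairs only opposite degrees. By Lemmas \ref{lem:reduced} and \ref{lem:list}, the space $J^\flat(\Gamma)$ is therefore spanned by the reduced foams of degree at most $2e$. List them and compute their Gram matrix by \eqref{eq:state sum}. The ranks of the homogeneous blocks of its constant term give the graded dimension.

For $\brak\Gamma$, it suffices to compute a bound for the degrees of a set of generators. The relations are then the kernel of a finite Gram matrix over $R$, which can be found with Gr\"obner bases.

We first remove $E_1$. We have $R=R_0[E_1]$, where
\[
R_0=\F[x_1+x_2,\,x_1+x_3]^{S_3}\cong R/(E_1)=\F[E_2,E_3].
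\]
Replacing every dot $u$ by $u+E_1$ is a change of basis in the free module on foams. After this change all evaluations lie in $R_0$, since $x_i+E_1=x_j+x_k$. Hence $\brak\Gamma\cong L\otimes_{R_0}R$, where $L$ is the state space for the map $R\to R/(E_1)$. It suffices to bound the degrees of generators of $L$. Let $t=\Tait(\Gamma)$. If $t=0$ then $L=0$, so assume that $t>0$.

We claim that the form on $L$ has rank $t$ at every point $(E_2,E_3)\neq(0,0)$ over the algebraic closure of $\F$. If $E_3=0$, this is Lemma \ref{lem:basis} with $P=E_2$. If $E_3\neq0$, then $x_1,x_2,x_3$ are distinct, because $\prod_{i<j}(x_i+x_j)=E_1E_2+E_3$. Anchor points labeled by any single color are then polynomials in $u$, by Lagrange interpolation. Each Tait coloring extends to the foam underlying $G_\sigma$, where $\sigma$ is its set of edges of color $3$: color the phantom facets $3$, and color each disk of the body like a checkerboard. Anchor every facet by its color. The resulting $t$ foams have a diagonal Gram matrix with nonzero entries, which proves the claim.

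By the Nullstellensatz, the $t\times t$ minors of the form generate an ideal of finite codimension in $R_0$. Since $R_0$ is Noetherian, the same holds for the Gram matrix of the reduced foams of degree at most $\delta$, once $\delta$ is large. This condition can be tested, so we can find such a $\delta$. Let $M\subset L$ be generated by these foams. Then $M$ and $L$ both have rank $t$, and the form gives inclusions
\[
M\subset L\subset M^*=\Hom_{R_0}(M,R_0).
\]
By Cramer's rule, each of the minors annihilates $M^*/M$. So $M^*/M$ is finite-dimensional, and we can compute an upper bound $\delta'$ for its degrees. The modules $M$ and $L$ agree in degrees above $\delta'$. Hence $L$ is generated in degrees at most $\max(\delta,\delta')$.
\end{proof}

\end{document}
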